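\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newcommand{\re}{{\mathbb R}}
\newcommand{\be}{{\boldsymbol{e}}}
\newcommand{\eop}{{\hfill $\Box$}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}


\title{Optimal transport between arbitrary convex domains:
dimension-free H\"older exponents up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}

We show that the exponent in Caffarelli's boundary regularity theorem can be taken
independent of the dimension. For every pair of bounded convex domains in~$\re^n$, the optimal
transport map and its inverse are H\"older continuous up to the boundary with the exponent
$1/(3\sqrt K-2)$, where $K>1$ bounds the product of the ratios $\sup/\inf$ of the two
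densities. In every dimension $n\ge 3$, this dependence on~$K$ has the optimal order, both as
$K\to\infty$ and as $K\to 1$. A dimension-free exponent is also obtained for densities that
vanish at the boundary as powers of the distance. The proof is based on a monotonicity formula
and does not use the regularity theory of the Monge--Amp\`ere equation.

\bigskip

\noindent \textbf{Key words:} {\em optimal transport, Brenier map, Monge--Amp\`ere equation,
convex domain, boundary regularity, H\"older exponent, monotonicity formula, log-concave function}
\smallskip

\begin{flushright}
\noindent \textbf{AMS 2020 subject classification} {\em 35J96, 49Q22, 35B65, 52A40}
\end{flushright}

\end{abstract}
\bigskip

\begin{center}
\large{\textbf{1. Introduction}}
\end{center}
\bigskip

The {\em Brenier map} moves one probability density in~$\re^n$ to another at the least quadratic
cost. If the densities live on bounded convex domains and are bounded away from zero and infinity,
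then, by a theorem of Caffarelli~\cite{C3}, this map is H\"older continuous up to the boundary.
The classical proof says little about the exponent. Does it deteriorate as the dimension grows?
How fast does it decay when the densities oscillate more? Can edges and vertices of the domains
make it much smaller than at interior points? In this paper we answer these questions. We give an
explicit exponent which is valid in all dimensions and for all bounded convex domains, and we show
that for $n\ge 3$, it can be improved at most by an absolute factor.

Note that it is the exponent that is dimension-free. The multiplicative constants in our
H\"older estimates do depend on~$n$.
\medskip

\textbf{Brenier maps}. Let $X,Y\subset \re^n$ be bounded open convex sets and let $f,g$ be
probability densities on $X$ and $Y$ of the form
\begin{equation}\label{eq.dens}
f\ =\ f_0\,\varphi^{\,a},\qquad g\ =\ g_0\,\psi^{\,b},\qquad\quad
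\frac{\sup f_0}{\inf f_0}\,\cdot\,\frac{\sup g_0}{\inf g_0}\ \le\ K\ <\ \infty .
\end{equation}
Here $f_0,g_0$ are positive Borel functions, $\varphi,\psi$ are positive concave functions on $X$
and~$Y$, and $a,b\ge 0$. The main case is that of {\em non-degenerate} densities, when $a=b=0$.
The distance to the boundary of a convex set is concave, so~(\ref{eq.dens}) also covers the densities
comparable to powers of that distance. By Brenier's theorem~\cite{B}, there is an (a.e.) unique map
$T=\nabla u$ with a convex potential~$u$ that pushes $f\,dx$ forward to $g\,dy$. The potential is
a weak solution of the problem
\begin{equation}\label{eq.main}
\det D^2u(x)\ =\ \frac{f(x)}{g(\nabla u(x))}\,,\qquad \nabla u(X)\ =\ Y .
\end{equation}
\smallskip

\textbf{Interior and boundary regularity}. The interior $C^{1,\alpha}$ estimate for the
Monge--Amp\`ere equation with a non-degenerate right hand side was proved in~\cite{C1,C2} and was
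extended up to the boundary for problem~(\ref{eq.main}) in~\cite{C3}. Jhaveri and Savin~\cite{JS}
generalized the latter result to doubling measures, which include~(\ref{eq.dens}). These proofs
normalize the sections of~$u$ by John's theorem at every scale, and the dimensional loss of each
normalization enters the exponent. Forzani and Maldonado~\cite{FM} made the interior exponent
explicit; it also depends on~$n$. Wang's examples~\cite{W} show that the regularity
has to deteriorate as $K\to\infty$. For recent sharp interior estimates in the plane,
see~\cite{LYYZ}.

More is known for continuous densities. The case of $C^{1,1}$ domains is treated in~\cite{CLW}.
For arbitrary convex domains, $T$ is H\"older continuous with every exponent below one. This was
proved by Savin and Yu~\cite{SY} for constant densities in the plane and by Collins and
Tong~\cite{CT} for positive Dini continuous densities in all dimensions. The map need not be
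Lipschitz even for constant densities, see~\cite{CT} and references therein. The main tool
of~\cite{CT} is a monotonicity formula for the mass of the sets $\{x:\ x\cdot\nabla u(x)\le h\}$;
a related formula appeared in~\cite{Y}. This is the closest predecessor of our method.
\medskip

\textbf{Dimension-free estimates}. The model result here is Caffarelli's contraction
theorem~\cite{C4}; see~\cite{K1} for its H\"older versions and~\cite{AF} for a recent extension.
Those results assume second order bounds on the logarithm of a source density defined on the
whole space. They apply neither to measurable densities nor to sources with a boundary. The lack of
dimension-free bounds in the classical regularity theory is discussed in~\cite{K2}.
\medskip

\textbf{The main results}. Let $\alpha_n(K)$ be the supremum of numbers $\alpha\le 1$ such that
$T\in C^{0,\alpha}(\overline X)$ for all bounded convex $X,Y\subset\re^n$ and all non-degenerate
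densities~(\ref{eq.dens}). We prove the following.
\smallskip

1) For non-degenerate densities and $K>1$, the maps $T$ and $T^{-1}$ are H\"older continuous up to
the boundary with the exponent $1/(3\sqrt K-2)$ (Theorem~\ref{th.10}). For instance, if each
density varies at most by a factor of two, then $T\in C^{0,1/4}(\overline X)$ in every dimension.
\smallskip

2) There is an absolute constant $c>0$ such that for all $n\ge 3$ and $K\ge 1$,
\begin{equation}\label{eq.two}
c\,\bigl(\sqrt K-1\bigr)\ \le\ \frac{1}{\alpha_n(K)}\,-\,1\ \le\ 3\,\bigl(\sqrt K-1\bigr)
\end{equation}
(Theorem~\ref{th.30}). The left inequality comes from singularities at interior points. Thus, no
convex boundary can change the order of the exponent. We do not find the exact value
of~$\alpha_n(K)$.
\smallskip

3) For all densities~(\ref{eq.dens}), the maps $T$ and $T^{-1}$ are H\"older continuous up to the
boundary with an explicit exponent depending only on $K$ and $a+b$ (Theorem~\ref{th.20}).
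\medskip

\textbf{Novelty}. To the best of our knowledge, all earlier global exponents for measurable densities
depend on the dimension. Instead of sections we use the measures $e^{-u/h}dx$ and $e^{-v/h}dy$,
where $v$ is the Legendre transform of~$u$. The width of the first measure in a given direction is
expressed by the R\'enyi entropy of its one-dimensional marginal. Combining this quantity with the
mass of the second measure, we obtain a differential inequality in~$h$ in which the dimension
contributes only the natural power~$h^n$. The rest is an extremal problem for log-concave functions
of one variable. John's theorem is applied once and affects only the constant. We never
differentiate~$T$, so this also gives a short new proof of the theorem of~\cite{C3}.
\medskip

\textbf{Notation}. We write $|E|$ for the Lebesgue measure of a set~$E$ and $E^{\circ}$ for its
polar. For $q\in(0,1]$, we always denote $z=(1-q)/q$. In Sections~2 and~3 the letters $c,C$ stand
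for positive constants that depend only on $n,a,b,q,K$, the diameters of $X,Y$, the upper and lower
bounds of $f_0,g_0$, and the suprema of $\varphi,\psi$. In Section~4 they are absolute constants.

Apart from Brenier's theorem, we need two classical facts. By John's theorem~\cite{J}, every convex
body $S\subset\re^n$ satisfies $x_*+E\subset S\subset x_*+nE$ for some point $x_*$ and some
ellipsoid $E$ centered at the origin. By Pr\'ekopa's theorem~\cite{P}, marginals of a log-concave
function are log-concave.

\vspace{1cm}

\begin{center}
\large{\textbf{2. The monotonicity formula}}
\end{center}
\medskip

\begin{center}
\textbf{2.1. Auxiliary results}
\end{center}
\medskip

Since $\nabla u\in Y$ a.e. on~$X$, the potential $u$ is Lipschitz on~$X$ and extends
to~$\overline X$. The function
$v(y)=\max_{x\in\overline X}\,\bigl(x\cdot y-u(x)\bigr)$ is convex and Lipschitz, and
$u(x)+v(y)\ge x\cdot y$ on $\overline X\times\overline Y$. A pair
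$(x,y)\in\overline X\times\overline Y$ for which this is an equality will be called a
{\em contact pair}. For a.e.~$x$, the pair $(x,Tx)$ is a contact pair, and $v$ is differentiable
at~$Tx$, because $g\,dy$ is absolutely continuous. At such points $\nabla v(Tx)=x$. Hence,
$\nabla v$ pushes $g\,dy$ forward to $f\,dx$, and $u,v$ play symmetric roles. By compactness, every
point of $\overline X$ and every point of $\overline Y$ belongs to some contact pair.

Fix a contact pair $(x_0,y_0)$ and put
$$
U(x)\ =\ u(x)+v(y_0)-x\cdot y_0,\qquad V(y)\ =\ v(y)+u(x_0)-x_0\cdot y .
$$
We translate $X$ and $Y$ so that $x_0=y_0=0$. Then $U,V\ge 0$, $\ U(0)=V(0)=0$, $\ T=\nabla U$, and
\begin{equation}\label{eq.young}
U(x)+V(y)\ \ge\ x\cdot y\quad \mbox{on}\ \ \overline X\times\overline Y,\qquad\quad
U(x)+V(Tx)\ =\ x\cdot Tx\quad \mbox{a.e.}
\end{equation}
Fix also a unit vector~$\be$. For $h>0$ and $q\in(0,1]$, define
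$$
M(h)\ =\ \int_X e^{-U/h}\varphi^{\,a}\,dx,\qquad\quad N(h)\ =\ \int_Y e^{-V/h}\psi^{\,b}\,dy,
$$
$$
m_h(t)\ =\ \int_{X\cap\{x\cdot\be\,=\,t\}} e^{-U/h}\varphi^{\,a}\,d{\mathcal H}^{n-1},\qquad\quad
R(h)\ =\ \int_{\re} m_h(t)^q\,dt .
$$
The function $m_h$ is bounded and positive on the interval $\{x\cdot\be:\ x\in X\}$, vanishes
outside it, and is log-concave by Pr\'ekopa's theorem. Since $U,V$ are bounded, the functions
$M,N,R$ are continuously differentiable for $h>0$. None of the constants below depends on the contact
pair or on~$\be$.

\begin{lemma}\label{l.10}
We have $M(h)\le Ch^{n/2}$ and $N(h)\le Ch^{n/2}$ for all $h>0$. Furthermore, $N(1)\ge c$ and
$R(1)\ge c$.
\end{lemma}
{\tt Proof}. Let $S=\{x\in X:\ U(x)<h\}$. Take $x_*$ and $E$ from John's theorem for~$\overline S$
and put $S'=x_*+\frac{1}{2n}(S-x_*)$. Then $S'\subset x_*+\frac12E$. If $x\in S'$ is a point of
differentiability and $\xi\in\frac12E$, then $x+\xi\in\overline S$, and so
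$\xi\cdot Tx\le U(x+\xi)-U(x)\le h$. Thus, $Tx\in 2hE^{\circ}$ for a.e. $x\in S'$, and
$$
\Bigl(\int_{S'}f\,dx\Bigr)^2\ \le\ \sup f\cdot\bigl|\tfrac12E\bigr|\cdot\sup g\cdot|2hE^{\circ}|
\ \le\ Ch^n,
$$
because $|E|\,|E^{\circ}|$ depends only on~$n$. By concavity,
$\varphi\bigl(x_*+\frac{1}{2n}(x-x_*)\bigr)\ge\frac{1}{2n}\varphi(x)$. Therefore,
$$
\int_{\{U<h\}}\varphi^{\,a}\,dx\ \le\ (2n)^{n+a}\int_{S'}\varphi^{\,a}\,dx\ \le\ Ch^{n/2},
$$
and $M(h)=\int_0^{\infty}e^{-s}\int_{\{U<sh\}}\varphi^{\,a}\,dx\,ds\le Ch^{n/2}$. Next,
$U\le{\rm diam}\,X\cdot{\rm diam}\,Y$ and $\int_X\varphi^{\,a}dx\ge 1/\sup f_0$, hence $M(1)\ge c$.
The same arguments apply to~$N$. Finally, $m_1\le C$, and so
$R(1)\ge M(1)\,(\sup m_1)^{q-1}\ge c$.
\eop

We now estimate the derivatives of $R$ and~$N$. Consider the probability measure $\mu$ and the
functions $G,\tau$ on~$X$ given by
\begin{equation}\label{eq.G}
d\mu\ =\ \frac{e^{-U/h}\varphi^{\,a}}{M(h)}\,dx,\qquad
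G(x)\ =\ \frac{M(h)}{R(h)}\ m_h(x\cdot\be)^{q-1},\qquad
\tau(x)\ =\ \frac{2U(x)-x\cdot\nabla U(x)}{h}\,.
\end{equation}
Note that $\int G\,d\mu=1$ and that $\tau$ is bounded. The next lemma is the only place where the
boundary has to be dealt with. As in~\cite{CT}, its contribution has a favourable sign, and so
does that of the sub-homogeneous weights.

\begin{lemma}\label{l.20}
For all $h>0$ and $q\in(0,1]$, we have
\begin{equation}\label{eq.R}
\frac{2h}{q}\,\frac{R'(h)}{R(h)}\ \le\ n+a+z+\int_X\tau\,G\,d\mu ,
\end{equation}
\begin{equation}\label{eq.N}
2h\,\frac{N'(h)}{N(h)}\ \le\ n+b+\frac{1}{N(h)}\int_Y\frac{2V-y\cdot\nabla V}{h}\
e^{-V/h}\psi^{\,b}\,dy .
\end{equation}
\end{lemma}
{\tt Proof}. Let $\theta\in(0,1)$. Since $0\in\overline X$, we have $\theta X\subset X$ and
$\varphi(\theta x)\ge\theta\varphi(x)$. Put
$D_{\theta}(x)=\bigl(U(x)-\theta^{-2}U(\theta x)\bigr)/h$ and denote by $\overline D_{\theta}(t)$
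the mean value of $D_{\theta}$ over the slice $X\cap\{x\cdot\be=t\}$ with the weight
$e^{-U/h}\varphi^{\,a}$. The map $x\mapsto\theta x$ takes this slice into the slice
$X\cap\{x\cdot\be=\theta t\}$. Applying Jensen's inequality, we get
$$
m_{\theta^2h}(\theta t)\ \ge\ \theta^{\,n-1+a}\int_{X\cap\{x\cdot\be\,=\,t\}}
e^{D_{\theta}}\,e^{-U/h}\varphi^{\,a}\,d{\mathcal H}^{n-1}\ \ge\
\theta^{\,n-1+a}\,m_h(t)\,e^{\overline D_{\theta}(t)} .
$$
Raise this to the power~$q$, integrate in~$t$, and apply Jensen's inequality once more, now for the
probability density $m_h^q/R(h)$. This gives
$$
\ln R(\theta^2h)-\ln R(h)\ \ge\ \bigl(1+q(n-1+a)\bigr)\ln\theta\ +\ q\int_XD_{\theta}\,G\,d\mu .
$$
Divide by the negative number $q\ln\theta$ and let $\theta\to 1$. The function $U$ is Lipschitz,
hence $D_{\theta}/\ln\theta$ remains bounded and tends to $\tau$ a.e. Since $1/q=1+z$, we arrive
at~(\ref{eq.R}). If $q=1$, then $R=M$, $G=1$, and $z=0$. So,~(\ref{eq.N}) is
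inequality~(\ref{eq.R}) with $q=1$ written for $V$ instead of~$U$.
\eop

\begin{center}
\textbf{2.2. An extremal property of the exponential density}
\end{center}
\medskip

The distribution of $G$ with respect to $\mu$ is determined by the log-concave function~$m_h$.
For the density $e^{-s}$ on $(0,\infty)$, the corresponding function is
$$
G_0(s)\ =\ q\,e^{(1-q)s}.
$$
The exponential density is known to be extremal in comparisons of R\'enyi entropies of log-concave
densities, see, for instance,~\cite{FMW}. We need this principle in the following form.

\begin{lemma}\label{l.30}
For every $q\in(0,1)$ and every convex function $\Phi:(0,\infty)\to\re$, we have
$$
\int_X\Phi(G)\,d\mu\ \le\ \int_0^{\infty}\Phi\bigl(G_0(s)\bigr)\,e^{-s}\,ds .
$$
\end{lemma}
{\tt Proof}. The function $\Phi$ is an increasing limit of maxima of finitely many affine
functions. Each such maximum is an affine function plus a positive combination of the functions
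$(\,\cdot-\lambda)_+$, $\lambda>0$. Both $G$ and $G_0$ have mean value one. Hence, it suffices to
consider $\Phi=(\,\cdot-\lambda)_+$.

The left hand side is an integral over $\re$ of a function of~$m_h$, so we may replace $m_h$ by its
decreasing rearrangement. The length of the interval $\{m_h>e^{-s}\}$ is concave in~$s$ where it is
positive. Therefore, the rearrangement has the form $e^{-\omega}$, where $\omega$ is convex and
non-decreasing on an interval $(0,L)$ and $\omega=+\infty$ on $[L,\infty)$. Put
$J_q(t)=\int_t^Le^{-q\omega(s)}ds$. By convexity,
$q\bigl(\omega(t+s)-\omega(t)\bigr)\ge\omega(t+qs)-\omega(t)$ for $t\in(0,L)$ and $s>0$. Hence,
$$
e^{q\omega(t)}J_q(t)\ \le\ \int_0^{\infty}e^{\,\omega(t)-\omega(t+qs)}\,ds\ =\
\frac1q\ e^{\omega(t)}J_1(t).
$$
This means that $(\ln J_q)'\le q\,(\ln J_1)'$. Thus, if $J_1(t)/J_1(0)=e^{-s_0}$, then
$J_q(t)/J_q(0)\le e^{-qs_0}$. After the rearrangement, the set $\{G>\lambda\}$ is either empty or
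an interval $(t,L)$. In the latter case
$$
\int(G-\lambda)_+\,d\mu\ =\ \frac{J_q(t)}{J_q(0)}-\lambda\,\frac{J_1(t)}{J_1(0)}\ \le\
e^{-qs_0}-\lambda e^{-s_0}\ =\ \int_{s_0}^{\infty}(G_0-\lambda)\,e^{-s}\,ds ,
$$
which does not exceed $\int_0^{\infty}(G_0-\lambda)_+\,e^{-s}ds$.
\eop

\begin{center}
\textbf{2.3. The monotone quantity}
\end{center}
\medskip

For $A>0$ and $q\in(0,1)$, we set
\begin{equation}\label{eq.W}
\Phi_A(t)\ =\ \sup_{r>0,\ 1\le F\le K}\,(t-r)\ln\frac{rF}{A}\,,\qquad\quad
W(q,K)\ =\ \inf_{A>0}\ \int_0^{\infty}\Phi_A\bigl(G_0(s)\bigr)\,e^{-s}\,ds .
\end{equation}
The function $\Phi_A$ is finite, nonnegative and convex on $(0,\infty)$. The number $W(q,K)$ is
finite by Lemma~\ref{l.40} below. It involves neither the dimension nor the domains.

\begin{prop}\label{p.10}
Let $q\in(0,1)$ and $\kappa=\frac12\bigl(z+W(q,K)+a+b\bigr)$. Then for every contact pair and for
every unit vector~$\be$, the function
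$$
h\ \mapsto\ h^{-n-\kappa}\,R(h)^{1/q}\,N(h)
$$
is non-increasing on $(0,\infty)$.
\end{prop}
{\tt Proof}. By~(\ref{eq.young}), for a.e. $x$ and $y=Tx$, we have
$$
\tau(x)\ =\ \frac{U(x)-V(y)}{h}\ =\ -\,\frac{2V(y)-y\cdot\nabla V(y)}{h}\,.
$$
Since $T$ pushes $f_0\varphi^{\,a}dx$ forward to $g_0\psi^{\,b}dy$, it pushes the measure $r\,d\mu$,
where
$$
r(x)\ =\ \frac{M(h)}{N(h)}\ \frac{f_0(x)}{g_0(Tx)}\ e^{\tau(x)},
$$
forward to the probability measure $N(h)^{-1}e^{-V/h}\psi^{\,b}dy$. Consequently, $\int r\,d\mu=1$,
and the last term of~(\ref{eq.N}) is equal to $-\int\tau\,r\,d\mu$. Adding~(\ref{eq.R})
and~(\ref{eq.N}), we obtain
\begin{equation}\label{eq.sum}
2h\,\frac{d}{dh}\,\ln\bigl(R^{1/q}N\bigr)\ \le\ 2n+z+a+b+\int_X(G-r)\,\tau\,d\mu .
\end{equation}
The function $F(x)=\frac{\sup f_0}{\inf g_0}\cdot\frac{g_0(Tx)}{f_0(x)}$ takes values in $[1,K]$.
For every $A>0$, the functions $\tau$ and $\ln(rF/A)$ differ by a constant, and
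$\int(G-r)\,d\mu=0$. Therefore, by Lemma~\ref{l.30},
$$
\int_X(G-r)\,\tau\,d\mu\ =\ \int_X(G-r)\ln\frac{rF}{A}\ d\mu\ \le\ \int_X\Phi_A(G)\,d\mu\ \le\
\int_0^{\infty}\Phi_A(G_0)\,e^{-s}\,ds .
$$
Taking the infimum over~$A$, we see that the right hand side of~(\ref{eq.sum}) is at most
$2n+2\kappa$.
\eop

\bigskip

\begin{center}
\large{\textbf{3. H\"older estimates up to the boundary}}
\end{center}
\bigskip

Proposition~\ref{p.10} says that, as $h\to 0$, the measure $\mu$ cannot shrink too fast in any
direction. On the other hand, if $v$ is almost affine on a segment, then the measure $\mu$
corresponding to its midpoint is thin in the direction of that segment. Comparing these two facts,
we get the H\"older estimate.

\begin{prop}\label{p.20}
Suppose numbers $q,\alpha\in(0,1)$ satisfy
\begin{equation}\label{eq.cond}
W(q,K)+a+b\ \le\ z\,-\,\frac{2\alpha z}{1+\alpha}\ ;
\end{equation}
then $T$ coincides a.e. with a homeomorphism of $\overline X$ onto $\overline Y$ such that
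\begin{equation}\label{eq.holder}
c\,|x_1-x_2|^{1/\alpha}\ \le\ |Tx_1-Tx_2|\ \le\ C\,|x_1-x_2|^{\alpha},\qquad
x_1,x_2\in\overline X ,
\end{equation}
where the constants may also depend on~$\alpha$.
\end{prop}
{\tt Proof}. Let $(x_1,y_1)$ and $(x_2,y_2)$ be contact pairs with $y_1\ne y_2$. Write
$y_1=y_0+\ell\be$, $y_2=y_0-\ell\be$, where $\ell>0$ and $|\be|=1$. The midpoint $y_0$ lies
in~$\overline Y$ and so belongs to a contact pair $(x_0,y_0)$. We apply the results of Section~2 to
this pair and to this vector~$\be$. Since $v(y_i)-v(y_0)\le x_i\cdot(y_i-y_0)$, we have, before the
translation,
$$
V(y_1)+V(y_2)\ =\ v(y_1)+v(y_2)-2v(y_0)\ \le\ \ell\,|x_1-x_2| .
$$
Take an arbitrary $h>\ell\,|x_1-x_2|$. After the translation we have $V(\pm\ell\be)\le h$,
and~(\ref{eq.young}) yields $U(x)\ge\ell\,|x\cdot\be|-h$ on~$X$. Hence,
$m_h(t)\le e^{1/2}\,e^{-\ell|t|/(2h)}\,m_{2h}(t)$. By H\"older's inequality with the exponents $1/q$
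and $1/(1-q)$,
$$
R(h)^{1/q}\ \le\ e^{1/2}\,M(2h)\,\Bigl(\int_{\re}e^{-\ell|t|/(2hz)}\,dt\Bigr)^{z}\ =\
e^{1/2}\,M(2h)\,\Bigl(\frac{4zh}{\ell}\Bigr)^{z}.
$$
Thus, by Lemma~\ref{l.10},
\begin{equation}\label{eq.up}
R(h)^{1/q}N(h)\ \le\ C\,h^n\,(h/\ell)^z .
\end{equation}
Condition~(\ref{eq.cond}) means that $\kappa\le z/(1+\alpha)$. So, if $h\le 1$, then
Proposition~\ref{p.10} and Lemma~\ref{l.10} give
\begin{equation}\label{eq.low}
R(h)^{1/q}N(h)\ \ge\ h^{n+\kappa}\,R(1)^{1/q}N(1)\ \ge\ c\,h^{\,n+z/(1+\alpha)} .
\end{equation}
It follows from~(\ref{eq.up}) and~(\ref{eq.low}) that $\ell\le Ch^{\alpha/(1+\alpha)}$. For $h>1$,
this is also true, because $Y$ is bounded. Letting $h\to\ell\,|x_1-x_2|$, we obtain
$\ell^{\,1+\alpha}\le C\ell^{\,\alpha}|x_1-x_2|^{\alpha}$, i.e.,
$$
|y_1-y_2|\ \le\ C\,|x_1-x_2|^{\alpha}.
$$
Condition~(\ref{eq.cond}) is symmetric in $f$ and~$g$, hence also
$|x_1-x_2|\le C|y_1-y_2|^{\alpha}$ for all contact pairs. Every point of $\overline X$ and
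of~$\overline Y$ belongs to a contact pair. Therefore, the contact pairs form the graph of a
homeomorphism of $\overline X$ onto $\overline Y$ satisfying~(\ref{eq.holder}), and it is equal
to $T$ a.e.
\eop

It remains to estimate the one-dimensional integral in~(\ref{eq.W}).

\begin{lemma}\label{l.40}
1) For all $q\in(0,1)$ and $K\ge 1$, we have $\ W(q,K)\le z+1+\ln(Kq^2)$.
\smallskip

2) If $K=k^2$ with $k>1$, and $q=1/(2k-1)$, then
$\ \displaystyle W(q,K)\le z-\frac{4(k-1)}{3k-1}$.
\end{lemma}
The proof is an elementary computation and is given in the Appendix. Now we can state the main result.

\begin{theorem}\label{th.10}
Let $X,Y\subset\re^n$ be arbitrary bounded open convex sets, let $K>1$, and let $f,g$ be positive
probability densities on $X,Y$ such that $\frac{\sup f}{\inf f}\cdot\frac{\sup g}{\inf g}\le K$.
Then the Brenier map is a homeomorphism of $\overline X$ onto $\overline Y$ which
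satisfies~(\ref{eq.holder}) with
$$
\alpha\ =\ \frac{1}{3\sqrt K-2}\,.
$$
In particular, $u\in C^{1,\alpha}(\overline X)$ and $v\in C^{1,\alpha}(\overline Y)$.
\end{theorem}
{\tt Proof}. Here $a=b=0$. Let $k=\sqrt K$ and $q=1/(2k-1)$. Then $z=2(k-1)$ and
$\frac{2\alpha z}{1+\alpha}=\frac{4(k-1)}{3k-1}$. By the second part of Lemma~\ref{l.40},
condition~(\ref{eq.cond}) holds, and we apply Proposition~\ref{p.20}.
\eop

For constant densities, every $K>1$ is admissible. This recovers the H\"older part of the results
of~\cite{SY,CT} in that case: the Brenier map between uniform measures on convex bodies
belongs to $C^{0,\alpha}(\overline X)$ for all $\alpha<1$.

\begin{theorem}\label{th.20}
For arbitrary densities of the form~(\ref{eq.dens}), the Brenier map is a homeomorphism of
$\overline X$ onto $\overline Y$ which satisfies~(\ref{eq.holder}) with
$$
\alpha\ =\ \frac{1}{5\sqrt{K\,e^{\,a+b}}}\,.
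$$
\end{theorem}
{\tt Proof}. Take $q=\alpha$. The first part of Lemma~\ref{l.40} gives
$W(q,K)+a+b\le z+1-\ln 25<z-2$. Since $\alpha z=1-q<1$, condition~(\ref{eq.cond}) holds.
\eop

\begin{remark}\label{r.10}
{\em The exponent has to depend on the order of degeneration. Indeed, the map
$T(x)=x^{1/(1+b)}$ pushes the uniform density on $(0,1)$ forward to $(1+b)\,y^{b}$. We do not claim
that the exponential dependence on $a+b$ in Theorem~\ref{th.20} is optimal.}
\end{remark}

\bigskip

\begin{center}
\large{\textbf{4. The order of the exponent is optimal for $n\ge 3$}}
\end{center}
\bigskip

In this section we construct Brenier maps between cylinders with a singularity at the center. Near
that point they are quasi-homogeneous, as are the examples in~\cite{W}. We use the partial Legendre
transform, which makes it easy to keep both domains convex. Let $B$ be the open unit ball
of~$\re^{n-1}$ and let $Q=[-1,1]\times\overline B$. The points of $Q$ are denoted by $(p,\xi)$.

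\begin{lemma}\label{l.50}
Let $w\in C^2(Q)$ be such that, away from the origin,
$$
w_{pp}>0,\qquad D^2_{\xi}w<0,\qquad
0\ <\ \lambda\ \le\ J\ =\ \frac{\det(-D^2_{\xi}w)}{w_{pp}}\ \le\ \Lambda .
$$
Suppose that for some $L_1,L_2>0$, we have $w_p(\pm1,\xi)=\pm L_1$ for all~$\xi$, and
$\nabla_{\xi}w(p,\xi)=-L_2\,\xi$ whenever $|\xi|=1$. Then
$T:\,(w_p,\xi)\mapsto(p,-\nabla_{\xi}w)$ is the Brenier map between non-degenerate densities on
$X=(-L_1,L_1)\times B$ and $Y=(-1,1)\times L_2B$, with $K=\Lambda/\lambda$.
\end{lemma}
{\tt Proof}. The map $(p,\xi)\mapsto(w_p,\xi)$ is a $C^1$ bijection of $Q$ onto $\overline X$ with
the Jacobian~$w_{pp}$. For each~$p$, the map $\xi\mapsto-\nabla_{\xi}w$ is continuous and injective
on~$\overline B$ and is equal to $L_2\xi$ on the sphere. Hence, its image is $L_2\overline B$. Thus,
$(p,\xi)\mapsto(p,-\nabla_{\xi}w)$ is a $C^1$ bijection of $Q$ onto $\overline Y$ with the Jacobian
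$\det(-D^2_{\xi}w)$. Consequently, $T$ pushes the density $J/|Y|$, regarded as a function on~$X$,
forward to the uniform density on~$Y$. Finally, $T$ is the gradient of the convex function
$u(x_1,\xi)=\max_{|p|\le1}\bigl(px_1-w(p,\xi)\bigr)$.
\eop

We fix two smooth functions on $[0,\infty)$. The function $\chi$ takes values in $[0,1]$, is equal to
one on $[0,\frac14]$, and vanishes on $[\frac12,\infty)$. The function $\vartheta$ satisfies
$0\le\vartheta'\le1$, is equal to $t$ on $[0,\frac12]$, and is constant on $[\frac34,\infty)$. In
particular, $t/2\le\vartheta(t)\le t$ on $[0,1]$.
\medskip

\begin{center}
\textbf{4.1. Large oscillation of the densities}
\end{center}
\medskip

\begin{prop}\label{p.30}
There is an absolute constant $C_1$ such that for every $\gamma\ge10$, we have
$\alpha_3(C_1\gamma^2)\le 1/(\gamma-1)$.
\end{prop}
{\tt Proof}. Let $n=3$. Denote
$$
k\ =\ \frac{4\gamma}{\gamma+2}\ \in\ (3,4),\qquad
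\sigma\ =\ 1-\frac2k\ =\ \frac12-\frac1{\gamma}\,,\qquad t=|p|^{\gamma},\qquad s=|\xi|^k .
$$
Then $|p|^{\gamma-2}=t^{2\sigma}$, $\ |\xi|^{k-2}=s^{\sigma}$, and $2/\gamma\le\sigma/2$. Consider
the function
$$
w\ =\ A\,(t-s)-w_1+w_2,\qquad
w_1\ =\ |\xi|^2\,\vartheta(t)^{\sigma}\chi\Bigl(\frac{s}{\vartheta(t)}\Bigr),\qquad
w_2\ =\ p^2\,\chi(t)\,\vartheta(s)^{2\sigma},
$$
where $w_1=0$ for $t=0$ and $A$ is a large absolute constant. Let us estimate the second
derivatives of $w_1$ and~$w_2$.
\smallskip

1. We have $w_1=\vartheta(t)\,H\bigl(\vartheta(t)^{-1/k}\xi\bigr)$, where
$H(\xi)=|\xi|^2\chi(|\xi|^k)$ is smooth, is supported in~$B$, and has $C^2$ norm bounded uniformly
in~$k$. Hence, $|\partial_tw_1|\le C$, $\ |\partial_t^2w_1|\le C/t$, and
$$
|\partial_p^2w_1|\ \le\ C\gamma^2t^{2\sigma},\qquad
|\partial_p\nabla_{\xi}w_1|\ \le\ C\gamma\,t^{3\sigma/2},\qquad
|D^2_{\xi}w_1|\ \le\ C\,t^{\sigma}.
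$$
In particular, $w_1\in C^2(Q)$. If $s\le\vartheta(t)/4$, then
$D^2_{\xi}w_1=2\vartheta(t)^{\sigma}I\ge t^{\sigma}I$. Otherwise, $t\le 8s$. In both cases,
$D^2_{\xi}w_1\ge(t^{\sigma}-Cs^{\sigma})\,I$.
\smallskip

2. For $s\le\frac12$, we have $\vartheta(s)^{2\sigma}=|\xi|^{2k-4}$ with $2k-4>2$. Hence,
$w_2\in C^2(Q)$ and
$$
|D^2_{\xi}w_2|\ \le\ C\,p^2|\xi|^{2k-6}\ =\ C\,t^{2/\gamma}s^{\,\sigma-2/\gamma}\ \le\
C\bigl(t^{\sigma/2}s^{\sigma/2}+s^{\sigma}\bigr)\ \le\ \tfrac12\,t^{\sigma}+C's^{\sigma}.
$$
The difference $\partial_p^2w_2-2\vartheta(s)^{2\sigma}$ vanishes for $t\le\frac14$ and is bounded
by $C\gamma^2$ for $t\ge\frac14$. So, its modulus is at most $C\gamma^2t^{2\sigma}$ everywhere.
\smallskip

3. We have $\partial_p^2t=\gamma(\gamma-1)t^{2\sigma}$ and
$3s^{\sigma}I\le D^2_{\xi}s\le12s^{\sigma}I$. Therefore, if the absolute constant $A$ is large
enough, then
$$
c\,(t+s)^{\sigma}I\ \le\ -D^2_{\xi}w\ \le\ C\,(t+s)^{\sigma}I,\qquad\quad
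c\,(t+s)^{2\sigma}\ \le\ w_{pp}\ \le\ C\gamma^2(t+s)^{2\sigma}.
$$
Since $\xi\in\re^2$, it follows that $c\,\gamma^{-2}\le J\le C$.
\smallskip

Near $|p|=1$, the functions $w_1,w_2$ do not depend on~$p$, and near $|\xi|=1$, they do not depend
on~$\xi$. Thus, Lemma~\ref{l.50} applies with $L_1=A\gamma$, $L_2=Ak$, and $K=C_1\gamma^2$. On the
axis $\xi=0$ we have $w=A|p|^{\gamma}$. Hence, for $x_1\ge 0$, the first coordinate of $T(x_1,0)$ is
equal to $\bigl(x_1/(A\gamma)\bigr)^{1/(\gamma-1)}$, which completes the proof.
\eop

\begin{center}
\textbf{4.2. Small oscillation and the two-sided estimate}
\end{center}
\medskip

\begin{prop}\label{p.40}
There are absolute constants $\eta_0,C_2>0$ such that for every $\eta\in(0,\eta_0]$, we have
$\alpha_2(1+C_2\eta)\le1/(1+\eta)$.
\end{prop}
{\tt Proof}. Let $n=2$, $\ \rho^2=p^2+\xi^2$, and $w=(p^2-\xi^2)\,\vartheta(\rho^2)^{\eta/2}$.
The first and the second derivatives of $\ln\vartheta(\rho^2)$ are $O(\rho^{-1})$ and
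$O(\rho^{-2})$, respectively. Hence, $w\in C^2(Q)$ and
$$
w_{pp}\ =\ \bigl(2+O(\eta)\bigr)\,\vartheta(\rho^2)^{\eta/2},\qquad
w_{\xi\xi}\ =\ -\bigl(2+O(\eta)\bigr)\,\vartheta(\rho^2)^{\eta/2}.
$$
The factor $\vartheta(\rho^2)$ is constant near the boundary of~$Q$. So, for small~$\eta$,
Lemma~\ref{l.50} applies with $K=1+C_2\eta$. Since $w(p,0)=|p|^{2+\eta}$ near the origin, the first
coordinate of $T(x_1,0)$ is proportional to $x_1^{1/(1+\eta)}$ for small $x_1\ge 0$.
\eop

\begin{theorem}\label{th.30}
There is an absolute constant $c>0$ such that inequalities~(\ref{eq.two}) hold for all $n\ge3$ and
all $K\ge1$.
\end{theorem}
{\tt Proof}. Clearly, $\alpha_n(K)$ is non-increasing in~$K$. It is also non-increasing in~$n$,
since the direct product of a Brenier map with the identity map of an interval is a Brenier map
with the same~$K$. The right inequality follows from Theorem~\ref{th.10} (for $K=1$, by passing to
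the limit). If $K\ge100\,C_1$, then Proposition~\ref{p.30} with $\gamma=\sqrt{K/C_1}$ gives
$1/\alpha_n(K)-1\ge\gamma-2\ge\frac45\sqrt{K/C_1}$. If $K<100\,C_1$, then Proposition~\ref{p.40}
gives $1/\alpha_n(K)-1\ge\min\,\{\eta_0,\,(K-1)/C_2\}\ge c\,(\sqrt K-1)$.
\eop

\begin{cor}\label{c.10}
There is an absolute constant $c>0$ such that $c\,\alpha_3(K)\le\alpha_n(K)\le\alpha_3(K)$ for all
$n\ge3$ and $K\ge1$.
\end{cor}

Thus, up to an absolute factor, the worst exponent over all dimensions and all convex domains
already occurs at an interior point of a three-dimensional cylinder.

\bigskip

\begin{center}
\large{\textbf{Appendix}}
\end{center}
\bigskip

{\tt Proof of Lemma~\ref{l.40}.} For all positive $t,r,A,y$, we have
\begin{equation}\label{eq.el}
(t-r)\ln\frac rA\ \le\ t\,\Bigl(\ln\frac{t}{Ay}-1\Bigr)\ +\ A\,e^{\,y-1}.
\end{equation}
This follows by adding the inequalities $t\ln\frac{ry}{t}\le ry-t$ and
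$ry-r\ln\frac rA\le Ae^{y-1}$. Taking $r=t$, we see that the right hand side of~(\ref{eq.el}) is
nonnegative. Next, $G_0(s)e^{-s}=qe^{-qs}$ is a probability density on $(0,\infty)$, and
\begin{equation}\label{eq.int}
\int_0^{\infty}qe^{-qs}\ln G_0(s)\,ds\ =\ z+\ln q,\qquad\quad
\int_0^{\infty}qe^{-qs}\ln s\,ds\ =\ -\gamma_0-\ln q,
\end{equation}
where $\gamma_0=0.577\ldots$ is Euler's constant.
\smallskip

1) For $1\le F\le K$, we have $(t-r)\ln F\le t\ln K$. Apply~(\ref{eq.el}) with $t=G_0(s)$,
$A=e/2$, $y=s/2$ and integrate with the weight~$e^{-s}$. In view of~(\ref{eq.int}), we get
$$
W(q,K)\ \le\ \ln K+z+2\ln q+\ln 4+\gamma_0-1 ,
$$
and it remains to note that $\ln4+\gamma_0<2$.
\smallskip

2) Put $\beta=1-1/k\in(0,1)$. Then
$$
\frac1K\ =\ (1-\beta)^2,\qquad q\ =\ \frac{1-\beta}{1+\beta}\,,\qquad
\frac{4(k-1)}{3k-1}\ =\ \frac{4\beta}{2+\beta}\,.
$$
We estimate $\Phi_1(t)$. If $r\le t$, then $(t-r)\ln(rF)\le(t-r)\ln(rK)$, and we
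use~(\ref{eq.el}) with $A=1/K$. If $r>t$, then $(t-r)\ln(rF)\le(r-t)\ln\frac1r$, which is positive
only when $t<r<1$. In this case $r=t+(1-t)\lambda$ with $\lambda\in(0,1)$. By concavity,
$\ln r\ge(1-t)\ln\lambda$, and so $(r-t)\ln\frac1r\le(1-t)^2\lambda\ln\frac1{\lambda}\le(1-t)^2/e$.
Thus, for every $y>0$,
$$
\Phi_1(t)\ \le\ t\,\Bigl(\ln\frac{Kt}{y}-1\Bigr)\ +\ \frac{e^{\,y-1}}{K}\ +\ \frac{(1-t)_+^2}{e}\,.
$$
Take $t=G_0(s)$ and $y=1+\beta s$. Since $1-G_0(s)\le(1-q)(1-qs)\le(1-q)e^{-qs}$, integration gives
\begin{equation}\label{eq.W2}
W(q,K)\ \le\ z+\ln(Kq)-\beta\ -\ \int_0^{\infty}\ln\Bigl(1+\frac{\beta s}{q}\Bigr)e^{-s}ds\ +\
\frac{(1-q)^2}{e\,(1+2q)}\,.
\end{equation}
We have
$$
1+\frac{\beta s}{q}\ =\ \frac{1+\beta^2}{1-\beta}\,\bigl(1+\theta(s-1)\bigr),\qquad
\mbox{where}\quad \theta\ =\ \frac{\beta(1+\beta)}{1+\beta^2}\ \in\ (0,1).
$$
The identity $x-\ln(1+x)=x^2\int_0^1\frac{\lambda\,d\lambda}{1+\lambda x}$ shows that
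$$
-\,\frac{1}{\theta^2}\int_0^{\infty}\ln\bigl(1+\theta(s-1)\bigr)\,e^{-s}ds\ =\
\int_0^{\infty}\!\!\int_0^1\frac{\lambda\,(s-1)^2\,e^{-s}}{1+\lambda\theta(s-1)}\ d\lambda\,ds .
$$
The right hand side is convex in $\theta\in[0,1]$. It is equal to $\frac12$ at $\theta=0$ and to
$\gamma_0$ at $\theta=1$, hence it does not exceed~$\gamma_0$. Substituting into~(\ref{eq.W2}), we
obtain
$$
z-W(q,K)\ \ge\ \beta+\ln(1+\beta)+\ln(1+\beta^2)-\gamma_0\theta^2-
\frac{4\beta^2}{e\,(1+\beta)(3-\beta)}\,.
$$
We need to show that the right hand side is at least $4\beta/(2+\beta)$. Since
$\ln(1+x)\ge 2x/(2+x)$ for $x\ge0$, it suffices to check that
$$
\frac{1}{2+\beta}\ +\ \frac{2}{2+\beta^2}\ \ge\
\frac{4}{e\,(1+\beta)(3-\beta)}\ +\ \gamma_0\,\frac{(1+\beta)^2}{(1+\beta^2)^2}\,.
$$
Let $x=\beta^2$. We have $4/e<1.472$ and $2\beta\le\frac35+\frac53x$, whence
$\gamma_0(1+\beta)^2\le0.93+1.55\,x$. So, the last inequality follows from the two inequalities
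$$
\frac{1.472}{(1+\beta)(3-\beta)}\ \le\ \frac1{2+\beta}+0.04,\qquad\quad
\frac{0.93+1.55\,x}{(1+x)^2}\ \le\ \frac{2}{2+x}-0.04 .
$$
The first one is equivalent to $0.296+0.808\,\beta-\beta^2-0.04\,\beta^3\ge0$. This polynomial is
concave on $[0,1]$ and is positive at both ends. The second one is equivalent to
$0.06-0.23\,x+0.29\,x^2-0.04\,x^3\ge0$. On $[0,1]$ this polynomial is not less than
$0.06-0.23\,x+0.25\,x^2$, which has a negative discriminant.
\eop

\end{document}
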